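\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[prop]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\dist}{\operatorname{dist}}

\title{The phases of three-dimensional domino tilings\\ and of other non-planar dimer models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the dimer model on periodic bipartite graphs of any dimension, with no assumption of planarity. We show that the free energy is locally affine exactly where monomer correlations decay exponentially, and that its slope is then a lattice point of the Newton polytope. Everywhere else, the correlations are bounded below by a power law. This extends the Kenyon--Okounkov--Sheffield classification into frozen, gaseous and liquid phases. In particular, domino tilings of $\ZZ^d$ with a weight for each of the $2d$ types of domino have no gaseous phase: they are frozen if one weight exceeds the sum of the others, and critical otherwise.
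\end{abstract}

\section{Introduction}

Random domino and lozenge tilings of the plane are understood in great detail. Kasteleyn \cite{Ka} counted them with determinants, and Thurston \cite{Th} encoded them by height functions. Cohn, Kenyon and Propp \cite{CKP} found their entropy as a function of the slope. Kenyon, Okounkov and Sheffield \cite{KOS} then described the phase diagram of every periodic planar bipartite graph. The free energy is a convex function of an external field, and it is affine on each component of the complement of a closed set, the \emph{amoeba}. The slope on each component is a lattice point of the Newton polygon. These components are the \emph{frozen} and \emph{gaseous} phases, where correlations decay exponentially; the interior of the amoeba is the \emph{liquid} phase, where they decay polynomially. Sheffield \cite{Sh} obtained a similar quantization of slopes for a large class of height functions.

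Determinants and monotone height functions both become unavailable when we leave the plane. Milet and Saldanha \cite{MS} showed that new phenomena appear already for regions with two floors, where flips no longer connect the tilings. Freire, Klivans, Milet and Saldanha \cite{FKMS} identified the \emph{flux} as the three-dimensional counterpart of the slope. Chandgotia, Sheffield and Wolfram \cite{CSW} proved a large deviation principle for the flux. They showed that the entropy is strictly concave away from the edges of an octahedron, but left its regularity open.

Physicists expect three-dimensional tilings to be critical \cite{HKMS}. Taggi \cite{Ta} proved long-range order of monomers for uniform weights; see also \cite{QT}, and \cite{KTW} for other symmetric weights. These proofs rest on reflection positivity, which an external field destroys. Other non-planar results concern small perturbations of planar graphs \cite{GRT}, or models that retain a monotone height function \cite{La}.

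In this paper we show that the structure of the planar phase diagram does not depend on planarity. For a periodic bipartite graph in any dimension, define the amoeba as the set of fields near which the free energy is not affine. We prove the following.
\begin{itemize}
\item Outside the amoeba, the slope is a lattice point of the Newton polytope, and monomer correlations decay exponentially.
\item On the amoeba, the sum of the monomer correlations over a sphere stays bounded away from zero as the radius grows.
\end{itemize}
The Newton polytope of $\ZZ^3$ is an octahedron whose only lattice points are its vertices. We therefore obtain the phase diagram of three-dimensional dominoes, for all six weights. We also find that uniform tilings with an odd number of floors are always critical. Precise statements are collected in Section \ref{sec:conclusion}.

Our main tools are the theorem of Heilmann and Lieb \cite{HL} and the superposition of two matchings, a device which also underlies the drawings in \cite{MS}. Several ingredients have precedents. The measure of zeros that we use is the matching measure of \cite{ACH}. Inequalities obtained by exchanging two matchings along a path go back to \cite{HL,KRS}, and Csikv\'ari \cite{Cs} used them to control the zeros near the origin. Section \ref{sec:criterion} adapts the argument of Simon and Lieb \cite{Si,Li}, and Section \ref{sec:flat} ends with an iteration in the style of De Giorgi. The quantization of the slope is reminiscent of the theorem of Lieb, Schultz and Mattis \cite{LSM}, although its proof is different.

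Some parts of the planar theory remain out of reach. We do not prove that the free energy is strictly convex on the amoeba, and we do not find the exact decay of correlations there. Nor do we address connectivity by local moves.

The paper is organized as follows. Section \ref{sec:defs} contains definitions and the classical facts that we need. In Section \ref{sec:switch} we derive correlation inequalities, and in Section \ref{sec:criterion} a criterion for exponential decay. Section \ref{sec:flat} shows that the criterion holds wherever the free energy is locally affine, and Section \ref{sec:field} proves the converse. In Section \ref{sec:tori} we show that the slope is then a lattice point. Section \ref{sec:examples} discusses dominoes, and Section \ref{sec:conclusion} summarizes the results.

\section{Definitions and Notation}
\label{sec:defs}

A \emph{periodic graph} is a connected bipartite graph $G$ with the following structure.
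\begin{itemize}
\item A lattice $L\subset\RR^d$ acts freely on $G$, preserving the colors (black and white), with finitely many orbits of vertices and edges.
\item Each vertex $v$ has a position $x(v)\in\RR^d$, and $x$ is equivariant.
\item Each edge $e$ has a weight $a_e>0$, and the weights are invariant.
\item Each edge of the finite multigraph $\bar G=G/L$ lies in a perfect matching of $\bar G$.
\end{itemize}
The letters $b$ and $w$ denote black and white vertices, and $\dist$ is the graph distance. Fix a set $V_0$ of representatives of the vertex orbits; its translates are the \emph{cells}. Each cell has as many black as white vertices. In the proofs we choose coordinates in which $L=\ZZ^d$.

For an edge $e=bw$ set $\delta(e)=x(w)-x(b)$, and for a finite matching $M$ set $D(M)=\sum_{e\in M}\delta(e)$. The \emph{Newton polytope} $\mathcal N$ is the convex hull of the vectors $D(M)$, where $M$ ranges over the perfect matchings of $\bar G$. These vectors lie in $\sigma+L$, where
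\[
\sigma=\sum_{w\in V_0}x(w)-\sum_{b\in V_0}x(b).
\]
We call the elements of $\sigma+L$ \emph{lattice points}.

An invariant probability measure $\mu$ on perfect matchings of $G$ has an entropy per cell $\operatorname{ent}(\mu)$ and a \emph{slope} $s(\mu)=\sum_{e\in\bar G}\mu(e\in M)\,\delta(e)$. By Birkhoff's theorem, $s(\mu)\in\mathcal N$. A \emph{field} $h\in\RR^d$ changes the weights to $a_e^h=a_e\exp(h\cdot\delta(e))$. The \emph{free energy} is the convex function
\[
F(h)=\max_\mu\Big(\operatorname{ent}(\mu)+\sum_{e\in\bar G}\mu(e\in M)\log a_e^h\Big).
\]
The \emph{amoeba} is the set of fields $h$ such that $F$ is not affine on any neighborhood of $h$.

We now allow uncovered vertices, or \emph{monomers}. For a finite graph $H$ with activities $\lambda_v$ on its vertices, let
\[
Z_H=\sum_{M}\ \prod_{e\in M}a^h_e\prod_{v\text{ uncovered}}\lambda_v ,
\]
where the sum runs over all matchings of $H$. We write $Z_H^h(\lambda)$ when the parameters need to be displayed; unless stated otherwise, all activities equal $\lambda>0$. A \emph{torus of size $n$} is a quotient $G/\Gamma$, where $\Gamma=n_1\ZZ\times\dots\times n_d\ZZ$ and $n\le n_i\le 2n$. It has $|\Gamma|:=n_1\cdots n_d$ cells. We use three classical facts.

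\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} (Heilmann and Lieb \cite{HL}.) If all activities have positive real part, then $Z_H\neq0$. Moreover $Z_H(\lambda)=\prod_j(\lambda-i\theta_j)$, where the $\theta_j$ are real and are bounded in terms of the degrees and weights.

\item\label{H2} (Locality \cite{HL,BGKNT}.) Suppose that all activities are positive, and that they lie in $[\lambda,2\lambda]$ within distance $R$ of $v$. Then $r_v(H)=Z_{H-v}/Z_H$ lies in $[c_\lambda,1/\lambda]$. It is determined by the ball of radius $R$ around $v$, up to an error that tends to $0$ as $R\to\infty$, uniformly in the rest of $H$. Indeed, the recursion $r_v(H)^{-1}=\lambda_v+\sum_{u\sim v}a^h_{uv}r_u(H-v)$ is a contraction for the logarithms of these ratios.

\item\label{H3} (Godsil \cite{Go}.) The power sum $\sum_j\theta_j^k$ is a sum over the vertices of $H$ of terms that depend only on the weighted ball of radius $k$ around the vertex.
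\end{enumerate}

For a torus of size $n$, let $\nu_{h,\Gamma}=|\Gamma|^{-1}\sum_j\delta_{\theta_j}$. By \ref{H3}, these symmetric measures converge to a measure $\nu_h$, and they have the \emph{same} moments as $\nu_h$ up to order $cn$, for some $c>0$. Hence the pressure per cell is
\[
P(h,\lambda)=\lim_{n\to\infty}\frac{\log Z^h_{G/\Gamma}(\lambda)}{|\Gamma|}=\frac12\int\log(\lambda^2+\theta^2)\,d\nu_h(\theta).
\]
The same limit is obtained from large cubes with arbitrary boundary vertices removed, since removing a vertex changes $\log Z$ by a bounded amount.

The function $P$ is convex in $h$. By the variational principle \cite{Ru}, it is given by the formula defining $F$, with monomers allowed and given weight $\lambda$. Since entropy is upper semicontinuous, $P(h,\lambda)$ decreases to $F(h)$ as $\lambda\downarrow0$. By Dini's theorem, the convergence is locally uniform. Thus $F(h)=\int\log|\theta|\,d\nu_h$. Set
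\[
Q=P-F,\qquad \rho=\lambda\,\partial_\lambda P=\int\frac{\lambda^2}{\lambda^2+\theta^2}\,d\nu_h,\qquad \Theta(h)=\int\frac{d\nu_h}{\theta^{2}}\in(0,\infty].
\]
Here $\rho$ is the expected number of monomers per cell, and $\Theta$ is the \emph{monomer susceptibility}. We have $\rho\le2Q$, and $\rho/\lambda^2$ increases to $\Theta(h)$ as $\lambda\downarrow0$.

By \ref{H2}, for each finite set $S$ of vertices the limit
\[
g_\lambda(S)=\lim_{H}Z_{H-S}(\lambda)/Z_H(\lambda)
\]
exists, along tori or along subgraphs exhausting $G$. The associated measures on matchings converge to an invariant measure $\mu_\lambda$. Under $\mu_\lambda$, all vertices of $S$ are monomers with probability $\lambda^{|S|}g_\lambda(S)$, and an edge $bw$ is present with probability $a^h_{bw}g_\lambda(b,w)$. We abbreviate $S\cup\{u\}$ and $S\setminus\{u\}$ by $S+u$ and $S-u$, with the convention that $g_\lambda(S+u)=0$ if $u\in S$.

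A \emph{limit correlation} at $h$ is a pointwise limit $g$ of $g_\lambda$ along a sequence $\lambda\downarrow0$; we shall see that one always exists. Along the same sequence, $\mu_\lambda$ converges to an invariant measure $\mu$ on perfect matchings, which we say is \emph{associated} with $g$. We say that $g$ \emph{decays exponentially} if $g(b,w)\le Ce^{-c\dist(b,w)}$ for all $b,w$ and some $C,c>0$. We drop the superscript $h$ when the field is fixed.

\section{Superimposing two matchings}
\label{sec:switch}

Let $S$ and $S'$ be disjoint sets of vertices of a finite graph $H$. An \emph{$(S,S')$-pair} consists of a matching $M$ of $H-S$ and a matching $M'$ of $H-S'$. Its weight is the product of their weights, divided by $Z_H^2$.

In the drawing of $M\cup M'$, each $v\in S\cup S'$ is an end of an alternating path, possibly of length zero. The other end is either a monomer or another vertex of $S\cup S'$. By parity, a path can join two vertices of the same set only if they have opposite colors. It can join $S$ to $S'$ only at vertices of equal color.

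To \emph{switch} a path is to exchange $M$ and $M'$ along it. This preserves the weight and is its own inverse. Each end that belongs to $S$ or $S'$ moves to the other set.

\begin{lemma}
\label{lemma:switch}
For every $\lambda>0$, the function $g=g_\lambda$ satisfies the following inequalities.
\begin{enumerate}[label=(\roman*)]
\item\label{i} $g(b)g(w)\le g(b,w)$.
\item\label{ii} If $v\in S$, then $g(S)\le g(v)g(S-v)+\sum_u g(u,v)g(S-u-v)$, where $u$ ranges over the vertices of $S$ whose color is opposite to that of $v$.
\item\label{iii} If $e=b'w'$ is an edge, then $a_e\,g(b,w')g(b',w)\le3g(b,w)$.
\item\label{iv} $\sum_w\big(g(b,w)-g(b)g(w)\big)\le g(b)/\lambda$.
\item\label{v} If $S$ is the disjoint union of $S_1$ and $S_2$, then
\[
|g(S)-g(S_1)g(S_2)|\le\sum_{\rm opp}g(u,v)g(S-u-v)+\sum_{\rm eq}g(S_1-u+v)g(S_2-v+u).
\]
The sums run over the pairs $(u,v)\in S_1\times S_2$ of opposite and of equal colors, respectively.
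\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to argue in a finite graph and pass to the limit.

For \ref{i}, take a $(\{b\},\{w\})$-pair. The path from $b$ cannot end at $w$, so switching it gives an $(\emptyset,\{b,w\})$-pair. For \ref{ii}, switch the path from $v$ in an $(S,\emptyset)$-pair, and sort the result according to the other end.

If $b'=b$ or $w'=w$, then \ref{iii} follows from the fact that the probability of $e$ is at most $1$. Otherwise, take a $(\{b,w'\},\{b',w\})$-pair. The path from $b'$ ends at $w$, at $b$, or at a monomer. Switch it, and then add $e$ to the first matching. In the three cases we obtain, injectively, a pair of type $(\{b,w\},\emptyset)$, $(\emptyset,\{b,w\})$ or $(\{b\},\{w\})$. Now apply \ref{i}.

For \ref{iv}, the $(\{b,w\},\emptyset)$-pairs in which $b$ is not joined to $w$ have total weight at most $g(b)g(w)$, as we see by switching the path from $b$. The weight of the remaining pairs, multiplied by $\lambda^2$, is the probability of an event for two independent matchings $M,M'$: that $b$ and $w$ are monomers of $M$ joined by a path. For different $w$ these events are disjoint. Each implies that $b$ is a monomer of $M$, which has probability $\lambda g(b)$.

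For \ref{v}, switch all paths that meet $S_2$. This is a bijection between the $(S,\emptyset)$-pairs and the $(S_1,S_2)$-pairs in which no path joins $S_1$ to $S_2$. In each of the remaining pairs some path joins $u\in S_1$ to $v\in S_2$. Switching that path bounds the remaining weights by the first and the second sum, respectively.
\end{proof}

The trivial bound $g_\lambda(b,w)\le\lambda^{-2}$ is useless for small $\lambda$. Periodicity allows us to improve it.

\begin{prop}
\label{prop:bound}
For each compact set of fields there are $\lambda_0>0$ and constants $C_m$ such that $\rho\le1/2$ and $g_\lambda(S)\le C_{|S|}$ for all $\lambda\le\lambda_0$, all $S$, and all fields in the set.
\end{prop}

\begin{proof}
Choose $\lambda_0$ so that $\rho\le2Q\le1/2$. For black vertices $b,b'$, set
\[
k(b,b')=\tfrac13\max_{w\sim b'}a_{b'w}\,g_\lambda(b,w).
\]
By Lemma \ref{lemma:switch}\ref{iii}, $k(b,b')k(b',b'')\le k(b,b'')$. For $z\in L$ and $j\ge1$ it follows that $k(b,b+z)^j\le k(b,b+jz)\le C\lambda^{-2}$. Letting $j\to\infty$ gives
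\begin{equation}
\label{eq:translate}
k(b,b+z)\le1.
\end{equation}

Let $m$ be the number of edges of $\bar G$, and call an edge \emph{heavy} if its probability under $\mu_\lambda$ is at least $1/(4m)$. A \emph{step} goes from a black vertex along a heavy edge, and then along any edge to a black vertex. If a step leads from $b_1$ to $b_2$, then $k(b_1,b_2)\ge c$ for a constant $c>0$.

We claim that in $\bar G$ every black vertex can be reached by steps from any given one, $b'$. Let $X\ni b'$ be the set of black vertices that can be reached, and let $Y$ be the set of white vertices joined to $X$ by a heavy edge. The neighborhood $N(Y)$ is contained in $X$. Adding up the probabilities of the edges at $X$ gives $|X|-\rho\le|Y|+1/4$. Hence $|N(Y)|\le|X|\le|Y|$, and in particular $Y\neq\emptyset$. Every perfect matching of $\bar G$ must then match $N(Y)$ to $Y$. Since every edge lies in a perfect matching, no edge leaves $Y\cup N(Y)$. As $\bar G$ is connected, this set is all of $\bar G$, and the claim follows.

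Thus, for any black vertices $b,b'$ of $G$, either $b'$ is a translate of $b$, or there is $z\in L$ with $k(b',b+z)\ge c'$, where $c'>0$ is a constant. In the second case $c'k(b,b')\le k(b,b+z)$. In both cases \eqref{eq:translate} bounds $k(b,b')$, and therefore $g_\lambda(b,w)\le C$ for all $b,w$.

On a torus there are as many black as white monomers, so $\sum_{b\in V_0}g_\lambda(b)=\sum_{w\in V_0}g_\lambda(w)$. By Lemma \ref{lemma:switch}\ref{i}, the product of these two sums is bounded, so $g_\lambda(v)\le C$. The bound for larger sets follows by induction from Lemma \ref{lemma:switch}\ref{ii}.
\end{proof}

In particular, limit correlations exist at every field.

\section{A criterion for exponential decay}
\label{sec:criterion}

Let $A(w)$ be the total weight of the edges at $w$. For an even integer $R\ge0$, set
\[
\kappa_R(g)=\max_b\sum_{w:\ \dist(b,w)=R+1}A(w)\,g(b,w).
\]

\begin{prop}
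\label{prop:criterion}
Let $g$ be a limit correlation at $h$. The following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $\Theta(h)<\infty$;
\item $\kappa_R(g)<1$ for some even $R$;
\item $g$ decays exponentially.
\end{enumerate}
When they hold, $g(v)=0$ for every vertex $v$.
\end{prop}

\begin{proof}
Assume (i). Then $\lambda g_\lambda(v)\le\rho\le\lambda^2\Theta(h)$, so $g(v)=0$. Lemma \ref{lemma:switch}\ref{iv}, whose terms are nonnegative, gives $\sum_wg(b,w)\le\Theta(h)$. This implies (ii). Since balls in $G$ grow polynomially, (iii) also implies (ii).

It remains to deduce (i) and (iii) from (ii). Let $S=\{b\}$, or $S=\{b,w\}$ with $\dist(b,w)>R+1$. Consider the path from $b$ in an $(S,\emptyset)$-pair $(M,M')$. It goes from black to white along $M'$, and from white to black along $M$.

\emph{Case 1: the path stays within distance $R+1$ of $b$.} It then ends at a monomer $u$ of $M$ or of $M'$. For a given $u$, these pairs have weight at most $\lambda g_\lambda(S+u)+\lambda g_\lambda(S)g_\lambda(u)$. By Proposition \ref{prop:bound}, their total weight is at most $C_R\lambda$.

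\emph{Case 2: the path reaches distance $R+2$.} It does so for the first time along an edge $e=w'b'$ of $M$ with $\dist(b,w')=R+1$. Remove $e$ from $M$ and switch the path from $b$ to $w'$. This gives an $(S-b+b',\{b,w'\})$-pair, injectively for each $e$.

Combining the two cases,
\begin{equation}
\label{eq:simon}
g_\lambda(S)\le C_R\lambda+\sum_{\dist(b,w')=R+1}\ \sum_{b'\sim w'}a_{b'w'}\,g_\lambda(b,w')\,g_\lambda(S-b+b').
\end{equation}

Choose $\kappa$ with $\kappa_R(g)<\kappa<1$. For small $\lambda$ in the sequence defining $g$, we have $\kappa_R(g_\lambda)\le\kappa$. Taking $S=\{b\}$ in \eqref{eq:simon} gives $\max_bg_\lambda(b)\le C_R\lambda/(1-\kappa)$. Thus $\rho/\lambda^2$ is bounded along the sequence, which proves (i).

Now take $S=\{b,w\}$ and pass to the limit. For $\dist(b,w)>R+1$ we obtain
\[
g(b,w)\le\kappa\max\{g(b',w):\dist(b,b')\le R+2\}.
\]
Since $g(b,w)$ is bounded, iterating this inequality proves (iii).
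\end{proof}

\section{The effect of a flat piece on the monomers}
\label{sec:flat}

We now relate the susceptibility to the shape of $F$. If the susceptibility is large, then monomers are joined by paths with distant ends. Such paths make $D(M)$ fluctuate, and this forces the pressure to be curved.

\begin{prop}
\label{prop:flat}
If $F$ is affine on a neighborhood of $h_0$, then $\Theta(h_0)<\infty$.
\end{prop}

\begin{proof}
Let $B_r$ be the closed ball of radius $r$ around $h_0$, and fix $r_*\le1$ such that $F$ is affine on $B_{r_*}$. We work with $h\in B_{r_*}$ and $\lambda\le\lambda_0$, where $\lambda_0$ comes from Proposition \ref{prop:bound}. Write $u(h,\lambda)=\rho/\lambda^2$.

Let $P_n=n^{-d}\log Z^h_{G/n\ZZ^d}(\lambda)$, and let $M,M'$ be independent random matchings of this torus. The Laplacian of $P_n$ with respect to $h$ is
\[
\Delta P_n=\tfrac12n^{-d}\,\EE\,|D(M)-D(M')|^2 .
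\]
The difference $D(M)-D(M')$ is a sum over the components of the symmetric difference of $M$ and $M'$. Each component may be switched on its own without changing the probability, so the cross terms vanish. A path contributes, up to sign, the displacement between the ends of its lift to $G$.

A vertex $v$ is a monomer of $M$ but not of $M'$ with probability $p(1-p)$, where $p$ tends to $\lambda g_\lambda(v)\le1/2$. In that case $v$ is the end of a path. The probability that the other end is a given vertex $v'$ is asymptotically at most $\lambda^2g_\lambda(v,v')+\lambda^2g_\lambda(v)g_\lambda(v')\le C\lambda^2$. For $R\ge1$ there are at most $CR^d$ vertices $v'$ with $|x(v')-x(v)|\le R$. Counting only the paths of displacement greater than $R$, we get
\[
\liminf_{n\to\infty}\Delta P_n\ge\tfrac14R^2\big(\tfrac12\rho-C\lambda^2R^d\big).
\]
If $u\ge4C$, take $R=(u/4C)^{1/d}$; otherwise use $\Delta P_n\ge0$. With new constants,
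\begin{equation}
\label{eq:laplace}
\liminf_{n\to\infty}\Delta P_n\ge c\lambda^2\big(u^{1+2/d}-C\big).
\end{equation}

Let $q_r(\lambda)=\max_{h\in B_r}Q(h,\lambda)$, and suppose that $r+2\varepsilon\le r_*$. Choose a smooth function $\psi\ge0$, equal to $1$ on $B_{r+\varepsilon}$ and supported in $B_{r+2\varepsilon}$, with $\psi\le1$ and $|\Delta\psi|\le C\varepsilon^{-2}$. Since $F$ is affine on the support of $\psi$,
\[
\lim_{n\to\infty}\int\psi\,\Delta P_n=\int P\,\Delta\psi=\int Q\,\Delta\psi\le C\varepsilon^{-2}q_{r+2\varepsilon}(\lambda).
\]
Put $\alpha=d/(d+2)<1$. By Fatou's lemma, \eqref{eq:laplace} and H\"older's inequality,
\[
\int_{B_{r+\varepsilon}}u(h,\lambda)\,dh\le C\varepsilon^{-2}\Big(1+\frac{q_{r+2\varepsilon}(\lambda)}{\lambda^2}\Big)^{\alpha}.
\]

The function $Q$ is nonnegative. It is also convex in $h$ on $B_{r_*}$, because $F$ is affine there. Its value at a point of $B_r$ is thus at most its average over the ball of radius $\varepsilon$ around that point. Since $Q(h,\lambda)=\int_0^\lambda t\,u(h,t)\,dt$, we obtain
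\begin{equation}
\label{eq:iterate}
q_r(\lambda)\le C\varepsilon^{-d-2}\int_0^\lambda t\Big(1+\frac{q_{r+2\varepsilon}(t)}{t^2}\Big)^{\alpha}dt .
\end{equation}

Fix $\tau>0$ and define
\[
f(r)=1+\sup_{0<\lambda\le\lambda_0}\frac{q_r(\lambda)}{\max(\lambda,\tau)^2}.
\]
This is finite and increasing in $r$. Write $\bar\lambda=\max(\lambda,\tau)$. For $t\le\lambda$, the expression in parentheses in \eqref{eq:iterate} is at most $f(r+2\varepsilon)(\bar\lambda/t)^2$. Moreover $\int_0^{\bar\lambda}t(\bar\lambda/t)^{2\alpha}dt=\bar\lambda^2/(2-2\alpha)$. Therefore
\[
f(r)\le C\varepsilon^{-d-2}f(r+2\varepsilon)^\alpha ,
\]
where $C$ does not depend on $\tau$. For $r_j=(1-2^{-j-1})r_*$ this gives
\[
\log f(r_j)\le C(j+1)+\alpha\log f(r_{j+1}).
\]
Since $f(r_*)<\infty$, iteration yields $\log f(r_0)\le C\sum_{j\ge0}(j+1)\alpha^j$. This bound does not depend on $\tau$. Letting $\tau\to0$, we conclude that $\rho\le2Q\le C\lambda^2$ at $h_0$.
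\end{proof}

\section{Changing the field}
\label{sec:field}

We next prove the converse of Proposition \ref{prop:flat}. The proof also shows that $\nu_h$ has very little mass near the origin, which will be essential in Section \ref{sec:tori}.

\begin{prop}
\label{prop:field}
Suppose that a limit correlation $g$ at $h$ decays exponentially, and let $\mu$ be the associated measure. Then, for all sufficiently small $\zeta\in\RR^d$:
\begin{enumerate}[label=(\roman*)]
\item $\int\theta^{-2k}\,d\nu_{h+\zeta}<\infty$ for every $k\ge1$;
\item $F(h+\zeta)=F(h)+\zeta\cdot s(\mu)$.
\end{enumerate}
\end{prop}

Set $\varphi(w)=\zeta\cdot x(w)$, $\varphi(b)=-\zeta\cdot x(b)$ and $\varphi(S)=\sum_{v\in S}\varphi(v)$. On a finite subgraph $H$ of $G$, a change of field amounts to a change of activities:
\begin{equation}
\label{eq:gauge}
Z_H^{h+\zeta}\big((\lambda_v)_v\big)=e^{\varphi(H)}\,Z_H^h\big((\lambda_ve^{-\varphi(v)})_v\big).
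\end{equation}
Let $\tilde g(S)=e^{-\varphi(S)}g(S)$. We take $\zeta$ so small that $\tilde g(b,w)$ still decays exponentially. For a cube $\Lambda$ made of $\ell^d$ cells, consider the polynomial
\[
Y_\Lambda(\lambda)=\sum_{S\subset\Lambda}\tilde g(S)\lambda^{|S|}
=\lim_{\eta\downarrow0}\ \lim_{H\uparrow G}\frac{Z^h_H(\eta+\lambda e^{-\varphi}\mathbf 1_\Lambda)}{Z^h_H(\eta)},
\]
where $\eta$ runs through the sequence that defines $g$.

\begin{lemma}
\label{lemma:roots}
We have $Y_\Lambda(\lambda)=\prod_j(1+\lambda^2/t_j^2)$ with all $t_j>0$, and $\sum_jt_j^{-2k}\le C_k\ell^d$ for every $k\ge1$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:criterion}, $g$ vanishes on single vertices. Inequalities \ref{ii} and \ref{v} of Lemma \ref{lemma:switch} pass to the limit $g$. They also hold for $\tilde g$, since all their terms are multiplied by the same factor $e^{-\varphi(S)}$.

By \ref{ii} and induction, $\tilde g(S)=0$ unless $S$ has as many black as white vertices, and $\tilde g(S)\le C_{|S|}$. In particular, $Y_\Lambda$ is even. By \ref{H1} and Hurwitz's theorem, it has no zero with positive real part. Since $Y_\Lambda(0)=1$, the factorization follows.

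Suppose that $S_1$ and $S_2$ are at distance $r\ge1$ and have at most $m$ elements in total. Then
\begin{equation}
\label{eq:cluster}
|\tilde g(S_1\cup S_2)-\tilde g(S_1)\tilde g(S_2)|\le C_me^{-cr}.
\end{equation}
Indeed, each term of the first sum in \ref{v} contains a factor $\tilde g(u,v)$ with $\dist(u,v)\ge r$. For the second sum, apply \ref{ii} to $S_1-u+v$ at the vertex $v$; this produces such a factor again.

Extend $\tilde g$ to tuples of vertices, setting it to zero when an entry is repeated. The coefficient of $\lambda^m$ in $\log Y_\Lambda$ is
\[
\frac1{m!}\sum_{v\in\Lambda^m}\ \sum_{\pi}(-1)^{|\pi|-1}(|\pi|-1)!\prod_{I\in\pi}\tilde g\big((v_i)_{i\in I}\big),
\]
where $\pi$ runs over the partitions of $\{1,\dots,m\}$. The inner sum is a cumulant. It vanishes whenever the entries can be divided into two nonempty groups across which $\tilde g$ factorizes on all subtuples. A tuple of diameter $r\ge1$ can be divided into two groups at distance at least $r/m$. By \eqref{eq:cluster}, the inner sum is therefore $O(e^{-cr/m})$.

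Since balls grow polynomially, the coefficient is at most $C_m\ell^d$ in absolute value. For $m=2k$ it equals $\pm\frac1k\sum_jt_j^{-2k}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:field}]
Fix $\lambda>0$. By \eqref{eq:gauge}, $\partial_\lambda\log Y_\Lambda$ is a limit of sums $\sum_{v\in\Lambda}r_v(H)$. These ratios are computed with the field $h+\zeta$ and with positive activities that tend to $\lambda$ on $\Lambda$. By \ref{H2}, as $\ell\to\infty$,
\[
\frac1{\ell^d}\sum_j\frac{2\lambda}{\lambda^2+t_j^2}\ \longrightarrow\ \partial_\lambda P(h+\zeta,\lambda)=\int\frac{\lambda}{\lambda^2+\theta^2}\,d\nu_{h+\zeta}.
\]
The symmetric measures $\ell^{-d}\sum_j(\delta_{t_j}+\delta_{-t_j})$ have bounded mass, and the convergence above holds for every $\lambda>0$. Hence they converge vaguely to $\nu_{h+\zeta}$. Lemma \ref{lemma:roots} and Fatou's lemma now give (i).

For (ii), let $\xi$ be the set of vertices of $\Lambda$ that are matched to vertices outside $\Lambda$. Conditioning on $\xi$ gives
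\[
\lim_{H\uparrow G}\frac{Z^h_H(\eta+\lambda e^{-\varphi}\mathbf 1_\Lambda)}{Z^h_H(\eta)}
=\EE_{\mu_\eta}\frac{Z^h_{\Lambda-\xi}(\eta+\lambda e^{-\varphi})}{Z^h_{\Lambda-\xi}(\eta)} .
\]
Discard the sets $\xi$ that have probability zero under $\mu$, and let $\eta\downarrow0$. Using \eqref{eq:gauge} and $0<Z^h_{\Lambda-\xi}(0)\le Z^h_{\Lambda-\xi}(\lambda)$, we get
\[
Y_\Lambda(\lambda)\ge\EE_\mu\left[e^{-\varphi(\Lambda-\xi)}\,\frac{Z^{h+\zeta}_{\Lambda-\xi}(\lambda)}{Z^h_{\Lambda-\xi}(\lambda)}\right].
\]

Here $\varphi(\Lambda-\xi)$ is the sum of $\zeta\cdot\delta(e)$ over the edges of the matching that lie inside $\Lambda$. Its mean is $\ell^d(\zeta\cdot s(\mu)+o(1))$. On the other hand, $\log Y_\Lambda(\lambda)\le\lambda^2\sum_jt_j^{-2}\le C\lambda^2\ell^d$ by Lemma \ref{lemma:roots}. Applying Jensen's inequality and letting $\ell\to\infty$,
\[
P(h+\zeta,\lambda)-P(h,\lambda)-\zeta\cdot s(\mu)\le C\lambda^2 .
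\]
Letting $\lambda\downarrow0$ gives $F(h+\zeta)\le F(h)+\zeta\cdot s(\mu)$. The same holds for $-\zeta$, so convexity forces equality.
\end{proof}

\section{The slope on large tori}
\label{sec:tori}

On a torus, $D(M)$ is confined to a coset of $\Gamma$. This says nothing about the slope unless the torus approximates the infinite graph extremely well. We shall see that it does, because the number of zeros near the origin is an integer which is smaller than $1$.

\begin{prop}
\label{prop:tori}
Suppose that $F$ is affine near $h$, with slope $s$. Then, for every $m$, the tori of size $n$ satisfy
\begin{equation}
\label{eq:exact}
\log Z^h_{G/\Gamma}(0)=|\Gamma|\,F(h)+O(n^{-m}).
\end{equation}
Furthermore, $s$ is a lattice point of $\mathcal N$.
\end{prop}

\begin{proof}
By Propositions \ref{prop:flat}, \ref{prop:criterion} and \ref{prop:field}, all negative moments of $\nu_h$ are finite. Also $s=s(\mu)$ for some invariant measure $\mu$, so $s\in\mathcal N$.

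The measures $\nu_h$ and $\nu_{h,\Gamma}$ are supported in a fixed interval, and they have the same moments up to order $cn$. By Jackson's theorem \cite{Ri}, a function $f$ of class $C^k$ on that interval is within $C_kn^{-k}\|f\|_{C^k}$ of a polynomial of degree at most $cn$. Therefore
\begin{equation}
\label{eq:jackson}
\Big|\int f\,d\nu_{h,\Gamma}-\int f\,d\nu_h\Big|\le C_k\,n^{-k}\,\|f\|_{C^k}.
\end{equation}

Let $\chi:\RR\to[0,1]$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $\varepsilon=n^{-1/2}$. Applying \eqref{eq:jackson} to $\chi(\theta/\varepsilon)$ gives
\[
\nu_{h,\Gamma}[-\varepsilon,\varepsilon]\le\nu_h[-2\varepsilon,2\varepsilon]+O(n^{-k/2})=O(n^{-k/2}).
\]
Every atom of $\nu_{h,\Gamma}$ has mass at least $(2n)^{-d}$. Taking $k>2d$, we conclude that $\nu_{h,\Gamma}$ has no mass in $[-\varepsilon,\varepsilon]$ when $n$ is large.

Now let $f(\theta)=(1-\chi(2\theta/\varepsilon))\log|\theta|$. This function agrees with $\log|\theta|$ for $|\theta|\ge\varepsilon$, and $\|f\|_{C^k}=O(\varepsilon^{-k}\log n)$. Hence
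\[
\frac{\log Z^h_{G/\Gamma}(0)}{|\Gamma|}=\int f\,d\nu_{h,\Gamma}=\int f\,d\nu_h+O(n^{-k/2}\log n)=F(h)+O(n^{-k/2}\log n).
\]
Since $k$ is arbitrary, this proves \eqref{eq:exact}.

Let $M$ be a random perfect matching of $G/\Gamma$ with weights $a^h$, and fix a coordinate $i$. Formula \eqref{eq:exact} also holds at the fields $h\pm\beta e_i$, for a small fixed $\beta>0$. Dividing the partition functions, we obtain
\[
\EE\cosh\big(\beta(D_i(M)-|\Gamma|s_i)\big)\longrightarrow1 .
\]
Thus each torus of size $n$ has a perfect matching $M$ with $D_i(M)-|\Gamma|s_i=o(1)$.

Modulo $\Gamma$, the vector $D(M)$ is the sum of the positions of all white vertices minus that of all black vertices. Since each cell is balanced, $D(M)\in|\Gamma|\sigma+\Gamma$. Dividing the $i$-th coordinate by $n_i$, we find that the distance from
\[
(s_i-\sigma_i)\prod_{j\ne i}n_j
\]
to $\ZZ$ tends to zero. Take $n_j\in\{n,n+1\}$ for each $j\neq i$, and form the alternating sum over these $2^{d-1}$ choices. The sum equals $s_i-\sigma_i$, which must therefore be an integer.
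\end{proof}

\section{Examples}
\label{sec:examples}

\begin{example}[Dominoes in dimension $d\ge2$]
\label{ex:cubic}
Let $G=\ZZ^d$ and $x(v)=v$, and let $L$ be the lattice of vectors with even coordinate sum. For each of the $2d$ unit vectors $u$, give weight $a_u$ to the edges from $b$ to $b+u$. A field merely changes these weights, so we may take $h=0$. The polytope $\mathcal N$ is $\{s:\sum_i|s_i|\le1\}$. The lattice points are the integer vectors with odd coordinate sum, so the only ones in $\mathcal N$ are its vertices.

We claim that $F$ is affine near $0$ if and only if there is a unit vector $u_0$ with
\[
\kappa:=\frac1{a_{u_0}}\sum_{u\ne u_0}a_u<1 .
\]
Let $T$ be the brickwork tiling that matches each $b$ to $b+u_0$. A $T$-alternating path passes from a black vertex $b$ to the next one, $b+u_0-u$, for some $u\ne u_0$. Each such step increases the coordinate along $u_0$ by $1$ or $2$.

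Suppose first that $F$ is affine near $0$. By Proposition \ref{prop:tori}, its slope is a vertex $u_0$. Let $g$ be a limit correlation; it decays exponentially by Propositions \ref{prop:flat} and \ref{prop:criterion}. By Proposition \ref{prop:field}, the associated measure has slope $u_0$, so it is concentrated on $T$.

Consider a path $\gamma$ from $b$ to $w$ whose first, third, \dots, last edges belong to $T$. Write $a_T(\gamma)$ for the product of the weights of these edges, and $a'(\gamma)$ for the product over the other edges of $\gamma$. The $(\{b,w\},\emptyset)$-pairs in which $b$ is joined to $w$ by $\gamma$ have weight $a_T(\gamma)a'(\gamma)g_\lambda(\gamma)^2$, where $\gamma$ also denotes its vertex set. Now $a_T(\gamma)g_\lambda(\gamma)$ is the probability that all the edges of $T$ in $\gamma$ are present, and this tends to $1$. Summing over $\gamma$ gives
\[
\sum_wg(b,w)\ge\sum_\gamma\frac{a'(\gamma)}{a_T(\gamma)}=\frac1{a_{u_0}}\sum_{k\ge0}\kappa^k .
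\]
The left side is finite, so $\kappa<1$.

Conversely, suppose that $\kappa<1$. A matching of a torus of size $n$ differs from $T$ by disjoint alternating paths and cycles. The paths that start at a given black vertex have total relative weight at most $\lambda^2a_{u_0}^{-1}\sum_k\kappa^k$. A cycle must wind around the torus, so the cycles through that vertex have total relative weight $O(\kappa^{cn})$. It follows that $\log a_{u_0}\le P(0,\lambda)\le\log a_{u_0}+C\lambda^2$. The condition $\kappa<1$ persists under small fields, so $F(h)=\log a_{u_0}+h\cdot u_0$ near $0$.

This last direction is elementary, and freezing of this kind in three dimensions was already discussed in \cite{BNHF}. The content of the claim is that there is no other way for the model to be noncritical.
\end{example}

\begin{example}[Regions with $N$ floors]
\label{ex:floors}
Let $G=\ZZ^2\times\{1,\dots,N\}$, let $L\subset\ZZ^2$ be the even sublattice, and let $x$ be the horizontal projection. Give weight $1$ to the horizontal edges and any weight $t>0$ to the vertical ones. The case $N=2$ is the infinite version of the duplex regions of \cite{MS}.

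Taking two adjacent columns as a cell, we find that
\[
\mathcal N=\{|s_1|+|s_2|\le N\},\qquad \sigma+L=\{s\in\ZZ^2:s_1+s_2\equiv N \!\!\pmod 2\}.
\]
The symmetry $x\mapsto-x$ shows that $F$ is even. If $F$ is affine near $0$, its slope there must therefore be $0$. For odd $N$ this is not a lattice point, so $h=0$ lies in the amoeba for every $t$. For even $N$ our results allow a gaseous phase of slope $0$, and they do not decide whether it occurs for $t=1$.
\end{example}

\section{Conclusion}
\label{sec:conclusion}

We have studied the phases of dimer models without relying on determinants, height functions or reflection positivity. The following theorems summarize what we have proved.

\begin{theo}[Phases of a periodic graph]
\label{theo:general}
Let $G$ be a periodic graph in any dimension $d\ge1$, in the sense of Section \ref{sec:defs}.
\begin{enumerate}[label=(\roman*)]
\item\label{t:equiv} For a field $h$, the following are equivalent: $h$ lies outside the amoeba; $\Theta(h)<\infty$; some limit correlation at $h$ decays exponentially; every limit correlation at $h$ decays exponentially.
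\item\label{t:lattice} Each component of the complement of the amoeba is convex. On it, $F$ is affine and its slope is a lattice point of the Newton polytope. Distinct components have distinct slopes; in particular, there are finitely many components.
\item\label{t:tori} Outside the amoeba, the weighted number of perfect matchings of a torus of size $n$ is $e^{|\Gamma|F(h)}\big(1+O(n^{-m})\big)$ for every $m$.
\item\label{t:critical} If $h$ lies in the amoeba, then every limit correlation $g$ at $h$ satisfies
\[
\max_b\sum_{w:\ \dist(b,w)=r}g(b,w)\ \ge\ \frac1{\max_wA(w)}\qquad\text{for every odd } r\ge1 .
\]
\end{enumerate}
\end{theo}

\begin{proof}
Part \ref{t:equiv} combines Propositions \ref{prop:flat}, \ref{prop:criterion} and \ref{prop:field}. For \ref{t:lattice}, note that the set where the convex function $F$ equals its supporting affine function of a given slope is convex. The components are the nonempty interiors of these sets, and their slopes are lattice points by Proposition \ref{prop:tori}. Part \ref{t:tori} is \eqref{eq:exact}. For \ref{t:critical}, we have $\Theta(h)=\infty$ by \ref{t:equiv}, so Proposition \ref{prop:criterion} gives $\kappa_R(g)\ge1$ for every even $R$.
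\end{proof}

Call a model \emph{critical} if the field $h=0$ lies in its amoeba. Its monomer susceptibility is then infinite, and the lower bound in Theorem \ref{theo:general}\ref{t:critical} holds.

\begin{theo}[Phases of domino tilings]
\label{theo:dominoes}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Give an arbitrary positive weight to each of the $2d$ types of domino in $\ZZ^d$, where $d\ge2$. If one weight is greater than the sum of the others, the model is frozen in the corresponding brickwork tiling. Otherwise it is critical. In particular, there is no gaseous phase.
\item For domino tilings of $\ZZ^d$, the maximal entropy, as a function of the slope, has no conical point other than the vertices of $\mathcal N$. That is, its superdifferential at any other point has empty interior.
\item Domino tilings of $\ZZ^2\times\{1,\dots,N\}$ are critical whenever $N$ is odd, whatever the weight of the vertical dominoes.
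\end{enumerate}
\end{theo}

\begin{proof}
Part (i) is Example \ref{ex:cubic}, and (iii) is Example \ref{ex:floors}. For (ii), take all weights equal to $1$, so that $F$ is the Legendre transform of the negative of the maximal entropy. If the superdifferential at $s$ has an interior point, then $F$ is affine with slope $s$ on an open set. By Theorem \ref{theo:general}\ref{t:lattice}, $s$ is a lattice point of $\mathcal N$, hence a vertex.
\end{proof}

\end{document}
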